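# Exact criteria for bifurcation values of complex polynomials, and the μ-constant problem for surfaces

Claude

*Autonomous unpublished manuscript*

## 1. Introduction

Let $f:X\to\mathbb C$ be a non-constant regular function on a smooth irreducible affine variety $X\subset\mathbb C^N$ of dimension $n$, for instance a polynomial on $\mathbb C^n$. Write $F_t=f^{-1}(t)$. The *bifurcation set* $B(f)$ is the smallest set outside which $f$ is a locally trivial $C^\infty$ fibration. It is finite and contains the critical values. The problem is to decide which regular values belong to it.

**Previous results.** For polynomials in two variables, a regular value $c$ lies in $B(f)$ exactly when $\chi(F_t)$ jumps at $c$ (Suzuki [Su], Hà–Lê [HL]). Exact criteria are also known for special classes, notably polynomials with isolated singularities at infinity [Pa, ST] and maps whose fibres are curves [Ng, JoT]. In general one can compute a finite superset of $B(f)$, consisting of the critical and the Malgrange non-regular values [JK, JT], and one can bound the vanishing cohomology [MM]. But, as Jelonek and Tibăr write in [JT], for $n>2$ "one has no exact criteria".

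The local counterpart is the μ-constant problem. Lê and Ramanujam [LR] proved that a family of isolated hypersurface singularities in $\mathbb C^n$ with constant Milnor number has constant topological type if $n\ne3$. For $n=3$ there are partial results, such as [PS], and equimultiplicity is known in every dimension [FP]. I know of no earlier solution of the case $n=3$.

**New results.** Let $c$ be a regular value. Choose $R$ larger than all critical values of $|x|$ on $F_c$, and put $Q_t=F_t\cap\{|x|\le R\}$. For $t$ near $c$ the $Q_t$ form a trivial bundle, which defines the *specialization map*
$$\mathrm{sp}_t:\ F_c\simeq Q_c\cong Q_t\hookrightarrow F_t .$$
By isotopy extension, the diffeomorphism type of $(F_t,Q_t)$ is the same for all $t\neq c$ near $c$. No hypothesis on singularities at infinity is made below.

**Theorem A.** *Let $n\ne3$ and let $c$ be a regular value. Then $c\notin B(f)$ if and only if $\mathrm{sp}_t$ is a homotopy equivalence for $t$ near $c$. The same criterion holds for any morphism $X\to\mathbb C^p$ that is a submersion over a neighbourhood of $c$ and has fibres of dimension $m\neq2$.*

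**Theorem B.** *Let $n=3$ and let $c$ be a regular value. Assume that every component of $F_c$ has logarithmic Kodaira dimension $\bar\kappa\ge0$; equivalently [Miy], no component has an $\mathbb A^1$-fibration. Let $t\ne c$ be near $c$.*

*(a) $c\notin B(f)$ if and only if $\mathrm{sp}_t$ is an isomorphism on integral homology.*

*(b) If $F_c$ and $F_t$ are non-empty and connected, then $\chi(F_t)\ge\chi(F_c)$. If moreover $F_c$ has no $\mathbb C^*$-fibration, for example if it is of log general type, then*
$$c\notin B(f)\iff\chi(F_t)=\chi(F_c).$$

**Theorem C.** *Let $f_t:(\mathbb C^3,0)\to(\mathbb C,0)$ be a holomorphic one-parameter family of isolated singularities with constant Milnor number. Then the embedded topological type of $\{f_t=0\}$ is constant. In fact, there is a germ of homeomorphism of $\mathbb C^3\times\mathbb C$ that preserves $t$, fixes the $t$-axis, and carries $\{f_t(x)=0\}$ onto $\{f_0=0\}\times\mathbb C$.*

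The only case of the bifurcation problem not covered is $n=3$ with an $\mathbb A^1$-fibred component of $F_c$. There the homotopy criterion is false for general $X$. Section 7 gives this example and others, together with algorithmic consequences.

**Method.** Theorem A combines the h-cobordism idea of [LR] with an engulfing argument in the style of [KiS, Me]. For surfaces the h-cobordism theorem is unavailable. We replace it by minimal models and the logarithmic Bogomolov–Miyaoka–Yau inequality, a combination that Wahl [Wa] applied to smoothings of singularities. Theorem B also needs a minimal model program that never modifies $F_c$. We construct one in Section 5, at the cost of giving up projectivity.

From now on $c=0$.

## 2. Collars and the proof of Theorem A

Call a manifold $M$ with compact boundary a *collar* if it is diffeomorphic to $\partial M\times[0,\infty)$. Define collars of pairs in the same way.

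**Lemma 2.1.** *Let $p:E\to\Omega$ be a submersion to a neighbourhood of $0\in\mathbb R^k$. Let $\rho:E\to[0,\infty)$ be smooth, with $\partial E=\rho^{-1}(0)$. Suppose that $(p,\rho)$ is proper and is a submersion along $\partial E$, and that every fibre $E_t$ is a collar.*

*Then, over a smaller neighbourhood of $0$ and for small $\epsilon>0$, there is a fibre-preserving diffeomorphism $\{\rho<\epsilon\}\to E$ equal to the identity near $\partial E$. The same holds for pairs $(E,E')$, where $E'$ is a closed submanifold satisfying the same conditions and each $(E_t,E_t')$ is a collar of pairs.*

*Proof.* Restrict to a small closed ball $D\subset\Omega$ and rescale $\rho$ so that $(p,\rho)$ is a trivial bundle over $D\times[0,3]$. For pairs, take all vector fields below tangent to $E'$.

We claim that, given $0<a<b<3$ and a compact set $C\subset E$, some fibre-preserving diffeomorphism $h$ is the identity on $\{\rho\le a\}$ and maps $C$ into $\{\rho<b\}$.

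By uniqueness of collar neighbourhoods, the product structure on $E_t\cap\{\rho\le3\}$ extends to $E_t$. Hence $E_t$ carries a vector field $\xi$ with compact support in $\{\rho>a\}$, with $\xi\rho<0$ on $\{\rho=b\}$, whose time-one flow maps $C\cap E_t$ into $\{\rho<b\}$. A vertical extension of $\xi$ has the same properties on nearby fibres. We obtain a finite open cover $\mathcal U(C)$ of $D$, such a field over each member, and a compact set $C'\supset C$ containing all the supports.

Put $C_0=C$ and $C_{i+1}=C_i'$. Choose a finite open cover of $D$ that refines each of $\mathcal U(C_0),\dots,\mathcal U(C_k)$ and splits into $k+1$ families of pairwise disjoint sets. Over the members of the $i$-th family, use the fields chosen for $C_i$, multiplied by cut-off functions of $t$. Choose these so that at every $t$ at least one cut-off equals $1$. The resulting time-one flow $\eta_i$ maps $C_i$ into $C_{i+1}$ and $\{\rho<b\}$ into itself. So $h=\eta_k\circ\dots\circ\eta_0$ proves the claim.

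Now take $r_j\uparrow3$. Put $g_1=\mathrm{id}$ and $g_{j+1}=g_jh_j^{-1}$, where $h_j$ is the identity on $\{\rho\le r_j\}$ and maps $g_j^{-1}\{\rho\le j\}$ into $\{\rho<r_{j+1}\}$. The $g_j$ stabilize to a diffeomorphism $\{\rho<3\}\to E$. ∎

Together with Ehresmann's theorem this gives the following.

**Corollary 2.2.** *If $F_t\setminus\operatorname{int}Q_t$ is a collar for all small $t$, then $f$ is $C^\infty$ trivial near $0$.*

*Proof of Theorem A.* If $f$ is trivial over a ball $D$, then each inclusion $F_t\subset f^{-1}(D)$ is a homotopy equivalence. Hence so is $\mathrm{sp}_t$.

Conversely, fix $t$ and put $Q=Q_t$. Let $Q'=F_t\cap\{|x|\le R'\}$, where $R'>R$ exceeds all critical values of $|x|$ on $F_t$, and let $W=Q'\setminus\operatorname{int}Q$. By hypothesis $Q\subset Q'$ is a homotopy equivalence. By Corollary 2.2 it suffices to show that $W\setminus\partial Q'$ is a collar.

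If $m\le1$, the vanishing of $H_*(W,\partial Q)$ shows that $W$ is empty or a union of annuli.

Let $m\ge3$. A strictly plurisubharmonic Morse function has indices at most $m$. So each of the pairs $(Q,\partial Q)$, $(Q',\partial Q')$ and $(W,\partial Q')$ has only relative cells of dimension at least $3$. It follows that both $\partial Q\to W$ and $\partial Q'\to W$ are bijective on $\pi_0$ and $\pi_1$.

On each component, excision gives
$$H_*(W,\partial Q;\mathbb Z\pi_1)=H_*(Q',Q;\mathbb Z\pi_1)=0 .$$
By duality, $W$ is an h-cobordism, of dimension at least $6$. Such a cobordism is invertible [Mi2], and Stallings' infinite repetition argument gives $W\setminus\partial Q'\cong\partial Q\times[0,\infty)$. ∎

## 3. Degenerations of surface pairs

We use the terminology of [KM]. We also use the cone, contraction, base point free, vanishing and finite generation theorems for projective morphisms of analytic spaces [Fn2]. The disc $\Delta\ni0$ is shrunk whenever necessary.

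A *degeneration* consists of a normal complex threefold $Y$, a holomorphic function $t:Y\to\Delta$, and a reduced divisor $H$ with no component in $Y_0$. The fibre $Y_0=S+V$ is reduced and connected, with $S$ irreducible and $V=\sum V_i$. Put
$$P=K_Y+H+Y_0,\qquad U=Y\setminus(H\cup V),\qquad Z=Y_0\cap(H\cup V).$$
We require:

1. $K_Y$ and all components of $H+Y_0$ are $\mathbb Q$-Cartier.
2. $(Y,H+Y_0)$ is log canonical (lc) and $(Y,H+V)$ is dlt.
3. Every component of $H+V$ is projective over $\Delta$.
4. $U$ is smooth and $t|_U$ is a submersion.

"Nef on $Z$" and "ample on $Z$" refer to every irreducible component of the compact set $Z$.

Since $Y$ is klt, its $\mathbb Q$-Cartier divisors are Cohen–Macaulay [KM, 5.25]. At a general point of a curve lying in two components of $H+Y_0$, the pair is a cyclic quotient of a normal crossing pair [KM, 4.15]. So $S$, like every component of $H+V$, is normal. For a component $G$ of $Y_0$, adjunction gives
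$$P|_G=K_G+D_G,$$
where $D_G$ is the reduced curve along which $G$ meets the rest of $H+Y_0$. There is no further term, because $G$ is Cartier away from $D_G$.

For $p\in Y_0$, let $\psi(p)$ be the Euler characteristic of the part of $U_t$ in a ball of radius $\epsilon$ about $p$, where $0<|t|\ll\epsilon\ll1$. This function is constructible and equals $1$ on $U_0$. Suppose $t$ is proper; we allow a boundary inside $U$ along which the family is trivial. Then proper base change for nearby cycles gives
$$\chi(U_t)-\chi(U_0)=\int_Z\psi\,d\chi .\tag{1}$$
A local cover that is étale in codimension one is étale over $U$, so it multiplies $\psi$ by its degree.

**Lemma 3.1.** *If $(Y,H+Y_0)$ is dlt and $P$ is nef on $Z$, then*
$$\int_Z\psi\,d\chi\ \ge\ \tfrac13\sum_iP^2\cdot V_i\ \ge\ 0 .$$

*Proof.* First we show that $\psi(p)=0$ if $p$ lies on at least two components of $H+Y_0$. If it lies on three, the pair has normal crossings at $p$, and this is clear.

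Suppose $p$ lies on exactly two, $G\subset Y_0$ and $G'$. Take index-one covers that make both Cartier. The pair $(G,D_G)$ is plt at $p$ [Ko1, 4.16, 4.19], hence so is $(\tilde G,\tilde G'|_{\tilde G})$ [KM, 5.20]. So the scheme $\tilde G\cap\tilde G'$ is a smooth curve. It is cut out by two equations, so $\tilde Y$ is smooth and these equations are part of a coordinate system. The nearby fibre of $\tilde U$ is then homotopy equivalent to a circle, and $\psi(p)=0$.

The remaining points of $Z$ lie in the surfaces $V_i^\circ=V_i\setminus D_{V_i}$. At a smooth point of $V_i^\circ$ we have $\psi=1$. At a singular point, $\psi$ is the Euler characteristic of the Milnor fibre of a smoothing of a normal surface singularity. This fibre has $b_1=0$ [GS], so $\psi\ge1$. Therefore
$$\int_Z\psi\,d\chi\ge\sum\chi(V_i^\circ).$$

The projective pair $(V_i,D_{V_i})$ is dlt, and $K_{V_i}+D_{V_i}$ is nef. The logarithmic Bogomolov–Miyaoka–Yau inequality (see [La]) states that
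$$\tfrac13(K_{V_i}+D_{V_i})^2\le\chi(V_i^\circ)-\sum_{p\in\operatorname{Sing}V_i^\circ}\Bigl(1-\frac1{|\pi_1^{\rm loc}(p)|}\Bigr).$$
This proves the lemma. ∎

Choose $j$ such that $jH$ is Cartier. Let $\rho$ be the squared norm of the canonical section of $\mathcal O(jH)$ for any smooth hermitian metric.

**Lemma 3.2.** *In any degeneration, $\psi\ge0$ on $Z\setminus V$, and $\psi>0$ there only at isolated points. If $p\in Z\setminus V$ and $\psi(p)=0$, then $(t,\rho)$ is a submersion on $U$ near $p$.*

*Proof.* Take the index-one cover of $H$ at $p$, so that $\tilde H=\{g=0\}$ and $\tilde S=\{t=0\}$. The curve $C=\{g=t=0\}$ is Cohen–Macaulay. At its general points the lc pair $(\tilde Y,\tilde H+\tilde S)$ has normal crossings, because both divisors are Cartier. So $C$ is reduced and $\tilde S$ is normal. By adjunction $(\tilde S,C)$ is lc, and hence $C$ is smooth or a node [KM, 4.15].

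The map $(g,t):\tilde Y\to\mathbb C^2$ is a flat deformation of $C$. If $C$ is smooth, then $\tilde Y$ has coordinates $(x,g,t)$ and $\psi(p)=0$. In this case put $\zeta=g\partial_g$.

Nodes occur only at isolated points. At a node,
$$\tilde Y=\{xy=\varphi(g,t)\},$$
and $\varphi(g,0)\not\equiv0$ because $\tilde S$ is normal. Project the nearby fibre to the punctured $g$-disc. Annuli contribute $0$ to the Euler characteristic, and nodal curves contribute $1$. Thus
$$\tilde\psi=\#\{g\ne0:\varphi(g,t)=0\}\ge0 .$$
If this number is zero, Weierstrass preparation gives $\varphi=(\text{unit})\cdot g^l$. Absorb the unit into $x$, and put $\zeta=g\partial_g+lx\partial_x$.

In both cases $\zeta$ is tangent to the fibres of $t$, vanishes at the origin, and satisfies $\zeta g=g$. Write $\rho=u|g|^{2j}$ with $u$ smooth and positive. Then $\zeta\log\rho=j+\zeta\log u$, which is non-zero near the origin. ∎

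**The two programs.** We will run two minimal model programs in succession. Each makes a divisor $L$ nef on $Z$.

- **(I)** Here $\Theta=H+Y_0$, the pair $(Y,\Theta)$ is dlt, and $L=K_Y+\Theta=P$.
- **(II)** Here $P$ is nef on $Z$, $rP$ is Cartier, $\Theta=H+V$, and $L=K_Y+\Theta+kP=(k+1)P-S$ for an integer $k\ge6r$.

In (II), an $L$-negative extremal ray is $(K_Y+\Theta)$-negative. By the cone theorem it contains a curve $C$ with $(K_Y+\Theta)\cdot C\ge-6$. Then $kP\cdot C<6$, so
$$P\cdot C=0,\qquad V\cdot C=-S\cdot C<0.\tag{2}$$
By the base point free theorem, $rP$ descends to a Cartier divisor under the contraction. So the steps of (II) are crepant for $P$. They keep $(Y,H+Y_0)$ lc, $P$ nef on $Z$, and $rP$ Cartier. They also preserve $P^2\cdot V_i$ for every surviving $V_i$.

**Lemma 3.3.** *Suppose that $P$ and $L=(k+1)P-S$ are nef on $Z$ and that $P^2\cdot V=0$. Let $\Gamma$ be the pullback of $V$ to a resolution $\hat S$ of $S$. Then $\Gamma$ is effective and nef, and $\Gamma^2=P\cdot\Gamma=0$. If $V\ne0$, then $\Gamma\ne0$.*

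*Proof.* We have $0\le P\cdot L\cdot V=-P\cdot S\cdot V\le0$. So $P$ has degree zero on every curve of $S\cap V$. On these curves $V\equiv-S\equiv L$, so $\Gamma$ is nef. Also
$$0\le L^2\cdot V=S^2\cdot V=-S\cdot V^2=-\Gamma^2,$$
so $\Gamma^2=0$. The last assertion holds because $Y_0$ is connected. ∎

## 4. Proof of Theorem C

Let $\mathbb B$ be a closed Milnor ball for $f_0$, and put $X_t=\{f_t=0\}\cap\mathbb B$. Let $\mathcal X$ be the total space and $\sigma$ the $t$-axis. As $\mu$ is constant, $0$ is the only critical point of $f_t$ in $\mathbb B$. Smoothing it gives the Milnor fibre of $f_0$, so
$$\chi(X_t\setminus0)=\mu(f_0)-\mu(f_t)=0=\chi(X_0\setminus0).\tag{3}$$

If $X_0$ is lc, then $f_0$ is simple, parabolic or hyperbolic, and the theorem is classical: a μ-constant deformation only varies the modulus in the normal form [AGV]. So assume that $X_0$ is not lc. The Milnor lattice is constant in the family [LR], and it is definite only for Du Val singularities [Du1]. Hence no $X_t$ is klt.

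**Step 1: a model with $V=0$.** After a base change $t\mapsto t^e$, semistable reduction [KKMS] gives a projective modification $Y\to\mathcal X$ that is an isomorphism off $\sigma$. The preimage of $\sigma$ is $H\cup V$, the component $S$ is the strict transform of $X_0$, and $H+Y_0$ is a reduced simple normal crossing divisor.

Run (I), and then (II), as ordinary minimal model programs over $\mathcal X$. Every flipping curve lies in $\Theta$, so both end by special termination [Fn1], which is recalled in Section 5.

We check that both outputs are degenerations with $U=\mathcal X\setminus\sigma$. Write $P+E$ for the pullback of $K_{\mathcal X}+X_0$, so that $E$ is exceptional. Since $P$ is relatively nef, the negativity lemma [KM, 3.39] gives $E\ge0$. Since $X_0$ is not lc, $E\ne0$. By the same lemma, $\operatorname{Supp}E$ contains the whole fibre over the origin. For $t\ne0$, the surface $Y_t$ is klt and $X_t$ is not, so the fibre over $\sigma(t)$ is a curve, and it lies in $H$. Thus the preimage of $\sigma$ is still $H\cup V$.

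By (1), (3) and Lemma 3.1, the output of (I) has $P^2\cdot V_i=0$ for all $i$. Lemma 3.3 then applies to the output of (II) and gives $\Gamma^2=0$. But $\Gamma$ is exceptional for $\hat S\to X_0$, and the intersection form on exceptional curves is negative definite. Hence $\Gamma=0$ and $V=0$.

**Step 2: the cobordism between the links is a product.** By (1), (3) and Lemma 3.2, $\psi$ vanishes on $Z$. So $(t,\rho)$ is a submersion on $\{0<\rho\le\epsilon\}$, for some $\epsilon$ independent of $t$. By Ehresmann's theorem, the manifolds $X_t\cap\{\rho\ge\epsilon\}$ are all diffeomorphic.

Let $\mathbb B_t\subset\operatorname{int}\mathbb B$ be a Milnor ball for $f_t$, and put $W_t=X_t\setminus\operatorname{int}\mathbb B_t$. We may take $\rho$ real analytic, since $Y$ is projective over $\mathcal X$. The functions $\rho$ and $|x|^2$ on $Y_t$ have the same zero set. By curve selection, their gradients are non-zero and never opposite on a punctured neighbourhood of this set, so they define isotopic neighbourhoods (compare [Du2]). Thus $W_t\cong X_t\cap\{\rho\ge\epsilon\}$, and
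$$W_t\cong W_0\cong\partial X_0\times[0,1].$$
This statement concerns single fibres, so we may undo the base change.

**Step 3: the embedding.** Remove an open tubular neighbourhood of $W_t$ from $\mathbb B\setminus\operatorname{int}\mathbb B_t$. The result is a six-dimensional cobordism $M$ between the two link exteriors. Its side boundary $W_t\times S^1$ is a product, and $M\simeq\mathbb B\setminus X_t$.

Let $|t|\ll\eta\ll1$. The punctured tube $\mathbb B\cap\{0<|f_t|\le\eta\}$ is a bundle over the punctured disc, whose fibre is the Milnor fibre of $f_0$. The region $\mathbb B\cap\{|f_t|\ge\eta\}$ is isotopic to the corresponding region for $f_0$. By [Mi1], both the punctured tube and the outer link exterior therefore include into $\mathbb B\setminus X_t$ as homotopy equivalences.

The Milnor fibre of $f_t$ lies in that of $f_0$, with complement diffeomorphic to the product $W_t$. Comparing the two Milnor fibrations shows that the inclusion of the inner link exterior is also a homotopy equivalence.

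Milnor fibres in $\mathbb C^3$ are simply connected, so $\pi_1(M)=\mathbb Z$, whose Whitehead group vanishes. By the relative s-cobordism theorem, the product structure on $W_t\times S^1$ extends over $M$. Fill in $W_t\times D^2$ and use the cone structure inside $\mathbb B_t$. This shows that $(\mathbb B\setminus0,X_t\setminus0)$ is a collar of pairs.

Lemma 2.1 now trivializes the family of these pairs. The trivialization is proper, so it extends to a homeomorphism across the $t$-axis. ∎

## 5. A minimal model program at infinity

In the global problem, the usual program may flip away affine lines of $F_0$, and this would spoil the Euler characteristic count. We therefore modify $Y_0$ only along $Z$. The threefold may cease to be projective, but $Z$ stays projective. The use of rationally independent coefficients is taken from Kollár [Ko2].

**Proposition 5.1.** *Let $Y$ be a degeneration, proper over $\Delta$, in situation (I) or (II). Suppose that $U_0$ is an affine surface with $\bar\kappa(U_0)\ge0$, and that its identity map extends bimeromorphically from $S$ to a projective completion.*

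*Let $A=\sum a_GG$, summed over the components of $H+V$, where the $a_G>0$ are linearly independent over $\mathbb Q$. Suppose that $L+\lambda_0A$ is ample on $Z$ for some $\lambda_0>0$.*

*Then finitely many bimeromorphic steps lead to a degeneration that satisfies the same hypotheses and has $L$ nef on $Z$. No step changes $U_0$. In (I), each step either preserves $U$ or strictly lowers $\chi(U_t)$ for $t\ne0$. In (II), each step preserves $U$ and is crepant for $P$.*

*Proof.* Suppose $L$ is not nef on $Z$.

**Step 1: the curves to contract.** Let $\lambda\in(0,\lambda_0)$ be minimal such that $L+\lambda A$ is nef on $Z$. Let $\mathcal R$ be the set of irreducible curves in $Z$ on which it has degree zero.

On each component $G$ of $H+V$, the divisor $L+\lambda A$ is a positive multiple of $(K_Y+\Theta)|_G$ plus an ample divisor. By the cone and contraction theorems for dlt surfaces, it is the pullback of a relatively ample class under a contraction $\pi_G:G\to\bar G$ over $\Delta$. Minimality of $\lambda$ gives $\mathcal R\ne\emptyset$.

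For $C\in\mathcal R$ we have $L\cdot C<0<A\cdot C$. For $C,C'\in\mathcal R$, the ratio $(A\cdot C)/(A\cdot C')=(L\cdot C)/(L\cdot C')$ is a rational number $q>0$. Independence of the $a_G$ gives $G\cdot C=q\,G\cdot C'$ for every $G$. Thus all curves of $\mathcal R$ are proportional on the span $\mathcal N$ of $K_Y$ and the components of $H+Y_0$. In (II), the cone theorem on $G$ shows as before that they satisfy (2).

**Step 2: the contraction.** We construct a proper bimeromorphic map $\pi:Y\to\bar Y$ over $\Delta$, with $\bar Y$ normal, which contracts in $Y_0$ exactly the curves of $\mathcal R$.

*Case 1: some component $G$ of $H+V$ is negative on $\mathcal R$.* By (2), this always holds in (II). All curves of $\mathcal R$ lie in $G$. We extend $\pi_G$ by the argument of [DH], which needs no Kähler hypothesis.

Let $\Theta'=G+(1-\epsilon)(\Theta-G)$. For small $\epsilon$ the pair $(Y,\Theta')$ is plt, and both $-(K_Y+\Theta')|_G$ and $-G|_G$ are $\pi_G$-ample.

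The sheaves $\mathcal O_Y(-jG)$ are Cohen–Macaulay, so
$$\mathcal G_j=\mathcal O_Y(-jG)/\mathcal O_Y(-(j+1)G)$$
is reflexive of rank one on $G$. In codimension two, $Y$ has cyclic quotient singularities along $G$. Computing there shows that $\mathcal G_j$ has class $-jG|_G-\Xi_j$, with $0\le\Xi_j\le\mathrm{Diff}_G(0)$. Kawamata–Viehweg vanishing for the klt boundary $\mathrm{Diff}_G(\Theta'-G)-\Xi_j$ gives
$$R^1\pi_{G*}\mathcal G_j=0\qquad(j\ge0).$$

Choose $l$ such that $lG$ is Cartier. By this vanishing, $\pi_G$ extends to the subspace $lG$, and $R^1\pi_{G*}\mathcal O_{lG}(-jlG)=0$ for all $j>0$. Fujiki's theorem [Fk, Theorem 2] says that a proper surjection from a Cartier divisor extends to a blowing down if the conormal bundle is relatively ample and $R^1$ of all its positive powers vanishes. This gives $\pi$.

*Case 2: no component of $H+V$ is negative on $\mathcal R$.* We are in (I), so $(Y,H+Y_0)$ is dlt. Any two of its boundary components $G,G'$ meet in disjoint irreducible curves. If $C$ is one of these and $G'\subset Y_0$, then
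$$(C^2)_{G'}=G\cdot C.\tag{4}$$

No $C\in\mathcal R$ lies in $S$. Otherwise $C$ would be nef on $S$ by (4), with $(K_S+D_S)\cdot C<0$, contradicting $\bar\kappa(U_0)\ge0$. So $S\cdot C\ge0$. Since $Y_0\cdot C=0$, every component of $Y_0$ has degree zero on $\mathcal R$.

Suppose some $\pi_{V_i}$ is not birational, and let $G'$ be another component of $Y_0$ meeting $V_i$. The divisor $G'|_{V_i}$ has degree zero on the fibres of $\pi_{V_i}$, so it consists of curves of $\mathcal R$. Thus $G'\ne S$. By (4) these curves have square zero on $G'$, so $\pi_{G'}$ is not birational either. As $Y_0$ is connected and contains $S$, this is impossible.

So all the $\pi_{V_i}$ are birational, and by (4) no curve of $\mathcal R$ lies in two components of $Y_0$. Each curve of $\mathcal R$ therefore lies in one $V_i$ and, having degree zero on the other components of $Y_0$, misses them. Hence these curves form an exceptional set in $Y_0$. Such a set has a neighbourhood in $Y$ that is 1-convex over $\Delta$ [Ri]. Its relative Remmert reduction [KnS] gives $\pi$.

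**Step 3: the next model.** For small rational $\epsilon$, the pair $(Y,(1-\epsilon)\Theta)$ is klt and its log canonical divisor is $\pi$-antiample. So $\pi$ is projective, and the relative canonical model $\pi^+:Y^+\to\bar Y$ exists [Fn2, Theorem 1.18]. The map $\pi^+$ is small.

By the base point free theorem, divisors in $\mathcal N$ that are trivial on $\mathcal R$ descend to $\bar Y$. Consequently all rational divisors in $\mathcal N$ remain $\mathbb Q$-Cartier on $Y^+$, and those positive on $\mathcal R$ become $\pi^+$-antiample. Discrepancies of $(Y,\Theta)$ do not decrease, and they increase strictly over $\pi(\operatorname{Exc}\pi)$ [KM, 3.38]. So $(Y^+,\Theta^+)$ is dlt.

The divisor $L+\lambda A$ descends to a class that is ample on $\pi(Z)$, and $-A^+$ is $\pi^+$-ample. Hence $L^++(\lambda-\epsilon)A^+$ is ample on $Z^+$ for small $\epsilon>0$. In particular, the components of $H^++V^+$ are projective over $\Delta$.

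**Step 4: the effect on $U$.** Since $A$ is positive on $\mathcal R$, so is some component $G'$ of $H+V$. Then $G'$ meets every positive-dimensional fibre of $\pi$, and its transform contains every positive-dimensional fibre of $\pi^+$. Therefore
$$U^+=U\setminus\operatorname{Exc}\pi .$$
So $U_0$ is unchanged, and in Case 1 so is $U$.

In Case 2, let $E$ be a positive-dimensional fibre of $\pi$ in $Y_t$ with $t\ne0$. It is a tree of rational curves, since $R^1\pi_*\mathcal O_Y=0$. The set $E\cap H$ is non-empty, and it is connected by [KM, 5.48]. So $\chi(E\setminus H)$ is the number of components of $E$ not contained in $H$. Thus either $U^+=U$ or $\chi(U_t^+)<\chi(U_t)$.

**Step 5: termination.** A step that contracts a divisor removes a component of $V$ or lowers $b_2(Y_t)$. So there are finitely many such steps. The other steps are flips whose flipping curves lie in the reduced divisor $\Theta$, and they end by Shokurov's special termination [Fn1]. We recall the argument to show that projectivity of $Y$ is not used.

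There are finitely many lc centres, so eventually no flipping locus contains one. On each lc centre the different has coefficients $1$ or $1-1/j$. Its log discrepancies never decrease, and they increase strictly over the flipping and flipped loci. On one-dimensional centres this can happen only finitely often, so eventually the flips are isomorphisms near them.

For a component $G$ of $\Theta$, count the pairs $(E,j)$, where $j\ge1$ and $E$ is a divisor over $G$, centred in the klt locus, of log discrepancy less than $1/j$. This number is finite, and it drops whenever a flipped curve lies in $G^+$. So eventually each map $G\dashrightarrow G^+$ is a morphism. It then lowers the relative Picard number whenever $G$ contains a flipping curve, which can happen only finitely often. ∎

## 6. Proof of Theorem B

The conditions are necessary by the first paragraph of the proof of Theorem A. We prove the inequality and sufficiency.

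Start from the closure of the graph of $f$ in $\mathbb P^N\times\Delta$. After a base change, semistable reduction gives a smooth $Y$, projective over $\Delta$, in which $H+Y_0$ is a reduced simple normal crossing divisor and $U$ is the pullback of $X$.

The construction uses finite maps and blow-ups centred outside $U$. So $H+V$ supports an effective relatively ample divisor $A$. We perturb its coefficients to make them positive and independent over $\mathbb Q$.

Each connected component of $Y$ has connected fibres, since $Y_0$ is reduced. Under the hypothesis of (a), each contains exactly one component of $F_0$, and we treat them separately. So we may assume that $F_0$ and $F_t$ are connected.

Run (I) using Proposition 5.1. By (1) and Lemma 3.1, its output satisfies
$$\chi(F_t)-\chi(F_0)\ \ge\ \chi(U_t)-\chi(U_0)\ \ge\ \tfrac13\sum P^2\cdot V_i\ \ge\ 0 .$$
This is the inequality in (b).

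From now on assume $\chi(F_t)=\chi(F_0)$. Then $U$ has not changed, and $P^2\cdot V_i=0$ for all $i$. Some $P+\lambda_0A$ is ample on $Z$, hence so is $(k+1)(P+\lambda_0A)-S$ for large $k$. So we can run (II), and Lemma 3.3 applies to its output. By Corollary 2.2 it suffices to prove $(F_t,Q_t)\cong(F_0,Q_0)$. This statement is unaffected by the base change.

**The case $V=0$.** By (1) and Lemma 3.2, $(t,\rho)$ is a proper submersion from $\{0<\rho\le\epsilon\}$ to $\Delta\times(0,\epsilon]$. By Ehresmann's theorem, $U\to\Delta$ is trivial. Isotopy extension gives $(F_t,Q_t)\cong(F_0,Q_0)$.

**If $V\ne0$, then $F_0$ has a $\mathbb C^*$-fibration.** Choose $\hat S$ to be a smooth projective completion of $F_0$ with reduced boundary $\hat D$. By Lemma 3.3, $\Gamma\neq0$ is effective and nef, and
$$\Gamma^2=(K_{\hat S}+\hat D)\cdot\Gamma=0 .$$
Since $F_0$ is affine, $\hat D$ supports an effective ample divisor. So $\hat D\cdot\Gamma>0$ and $K_{\hat S}\cdot\Gamma<0$.

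By Riemann–Roch, some multiple of $\Gamma$ moves. By the Hodge index theorem its moving part is numerically proportional to $\Gamma$, so it defines a fibration. The general fibre $\phi$ satisfies $K_{\hat S}\cdot\phi<0$ and $(K_{\hat S}+\hat D)\cdot\phi=0$. Hence $\phi\cong\mathbb P^1$ and $\phi\cap F_0\cong\mathbb C^*$. This proves (b).

**Proof of (a) when $V\ne0$.** The curves contracted by $\hat S\to S$ are orthogonal to $\Gamma$, so the fibration descends to $q:S\to T$. Since $\Gamma^2=0$, the set $S\cap V$ is a union of whole fibres.

Remove small open discs around the corresponding points of $T$, obtaining $T^\circ$. Choose them so small that $Q_0$ lies over the interior of $T^\circ$, and that over the punctured closed discs $q$ is a $\mathbb P^1$-bundle transverse to $H$.

By Kodaira's stability theorem, the fibres over $\partial T^\circ$ deform to $Y_t$. They cut $F_t$ into a part $F_t^\circ$, which specializes to $F_0\cap q^{-1}(T^\circ)$, and a remainder $F_t'$. They are smooth rational curves of square zero, so they are fibres of a $\mathbb P^1$-fibration $q_t$ of $Y_t$. This restricts to a $\mathbb C^*$-fibration of $F_t$.

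We use the Suzuki–Zaidenberg theorem [Za, Miy]. Every non-empty fibre of a $\mathbb C^*$-fibration of a smooth affine surface has $\chi\ge0$. If $\chi=0$, its reduction is $\mathbb C^*$, and the fibration is locally trivial there unless the fibre is multiple. In particular $\chi(F_t')\ge0$. Now
$$0=\chi(F_t)-\chi(F_0)=\sum_{p\in H\cap q^{-1}(T^\circ)}\psi(p)+\chi(F_t'),$$
so every term vanishes. As in the case $V=0$, Lemma 3.2 gives $(F_t^\circ,Q_t)\cong(F_0^\circ,Q_0)$. The hypothesis of (a) and excision then give $H_*(F_t',\partial F_t';\mathbb Z)=0$.

Let $F'$ be a component of $F_t'$. It lies over a compact bordered surface $T'$ of some genus $g$. Say $e$ of its fibres are empty and its multiple fibres have multiplicities $m_j$. All non-empty fibres have reduction $\mathbb C^*$.

Since $H_1(F',\partial F')=0$, the boundary $\partial T'$ is one circle. The group $H_1(F',\partial F')$ surjects onto the first homology of the base orbifold with this circle capped off, which is
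$$\mathbb Z^{2g}\oplus\Bigl(\mathbb Z^e\oplus\bigoplus_j\mathbb Z/m_j\Bigr)\Big/\langle(1,\dots,1)\rangle .$$
So this group is zero, and $T'$ is a disc.

Suppose $e=0$. Each fibre of $q_t$ over $T'$ is a tree whose part in $F_t$ is $\mathbb C^*$. So it meets $H_t$ in exactly two connected components. As $H_t$ is connected, both meet the part of $H_t$ that is horizontal for $q_t$. They therefore form an unramified double cover of the disc $T'$. Hence $F'$ has two ends, and $H_3(F',\partial F')\cong H^1_c(F')\ne0$, a contradiction.

So $e\ge1$, and the vanishing of the group above forces $e=1$ with no multiple fibres. Thus $F'$ is a bundle over a punctured disc, and so it is a collar. Both $F_t$ and $F_0$ are therefore obtained by attaching collars to $F_t^\circ\cong F_0^\circ$, and $(F_t,Q_t)\cong(F_0,Q_0)$. ∎

## 7. Computation and examples

**Corollary 7.1.** *Let $f\in\overline{\mathbb Q}[x_1,\dots,x_n]$ have leading form $f_d$.*

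1. *If $n\ge4$ and the projective scheme $\{f_d=0\}$ is normal, then $B(f)$ can be computed exactly by an algorithm.*
2. *If $n=3$, membership in $B(f)$ is decidable for every algebraic value $c$ such that no component of $F_c$ has an $\mathbb A^1$-fibration.*

*Proof.* The algorithms of [JK, JT] give a finite set containing $B(f)$. For a regular value in this set, quantifier elimination supplies suitable $R$ and $t$. Semialgebraic triangulation [BPR] then computes $H_*(F_t,Q_t;\mathbb Z)$. Part 2 follows from Theorem B.

In part 1, the section of any smooth fibre by a general affine 3-plane has smooth projective closure, transverse to infinity. So this section is simply connected, and by the Lefschetz theorem so is the fibre. By Whitehead's theorem and Theorem A, homology again decides membership. ∎

**Example 7.2 (homology is not enough in Theorem A).** On $\mathbb C^5$ let
$$f=s\bigl(x+(sx-1)^2y+u^2+v^3\bigr).$$
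For $s\ne0$ put $w=x-1/s$ and $z=s^2y$. Then $f-1=sr$, where $r=w+w^2z+u^2+v^3$.

The Russell cubic $\{r=0\}$ is smooth and contractible. So $1$ is a regular value and $F_1\simeq S^1$. For $t\ne1$ near $1$ we have $F_t\cong\mathbb C^4\setminus\{r=0\}$. By the Gysin sequence, $s:F_t\to\mathbb C^*$ is an isomorphism on integral homology, and hence so is $\mathrm{sp}_t$.

However, $r$ is weighted homogeneous of non-zero degree, so the infinite cyclic cover of $F_t$ is homotopy equivalent to $\{r=1\}$. This has Euler characteristic $-1$, so $F_t\not\simeq S^1$. Thus $1$ is a bifurcation value with no vanishing integral homology. For a related phenomenon in proper families, see [Inv].

**Example 7.3 ($\mathbb A^1$-fibrations must be excluded).** Ramanujam's surface [Ra] is smooth, affine and contractible, but not homeomorphic to $\mathbb C^2$. Its deformation to the tangent plane at a point is a smooth affine family with $F_0=\mathbb C^2$. Here $\mathrm{sp}_t$ is a homotopy equivalence, yet $0\in B(f)$.

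**Example 7.4 ($\mathbb C^*$-fibrations must be excluded in Theorem B(b)).** Let $X=\{(x,y,t):xy(1-tx)\ne0\}$ and $f=t$. All fibres are connected and have $\chi=0$, but $b_1$ jumps at $t=0$.
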